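\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\G}{\mathcal G}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\title{The divergence of the post-Newtonian series for circular orbits around a Schwarzschild black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the post-Newtonian series for the gravitational-wave luminosity
of a test mass on a circular orbit around a Schwarzschild black hole diverges
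at every nonzero orbital velocity $v$. Each multipole has a convergent
power--log expansion, but for the sectoral multipole of degree $\ell$ the
radius of convergence is asymptotic to $(2/(15\ell))^{1/6}$, where the
monodromy of the Regge--Wheeler equation first becomes antiperiodic. Along a
sequence of degrees selected by the primes in an arithmetic progression, the
resulting singularity cannot be cancelled by the other multipoles. The series
remains asymptotic, and truncation at an order proportional to $v^{-6}$ leaves
an error $O(\exp(-cv^{-6}))$.
\end{abstract}

\section{Introduction and main results}
We settle the question of convergence for the post-Newtonian expansion of the
energy radiated by a test mass in circular orbit around a nonrotating black
hole. The series diverges however slow the orbit is. The obstruction comes from
the monodromy of the radial equation in the near zone. At velocities where this
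monodromy has a double eigenvalue, the luminosity itself stays regular, but its
separation into powers and logarithms does not. These velocities accumulate at
zero as the multipole degree grows.

Let a particle of mass $\mu$ circle a black hole of mass $M$ with angular
frequency $\Omega$. Use geometric units with $2M=1$, and put
$v=(M\Omega)^{1/3}$, so that $0<v<1/\sqrt3$. To first order in $\mu$, the
radiation in the multipole $(\ell,m)$ is governed by the Regge--Wheeler equation
\begin{equation}\label{rw}
\begin{gathered}
 f(fX')'+\Bigl[\omega^2-f\Bigl(\frac{\lambda}{r^2}-\frac3{r^3}\Bigr)\Bigr]X=0,\\
 f=1-1/r,\qquad \lambda=\ell(\ell+1),\qquad \omega=2mv^3,
\end{gathered}
\end{equation}
with a source at the orbital radius $r_0=1/(2v^2)$. The luminosity at infinity
is $\frac{32}5(\mu/M)^2v^{10}\eta(v)$, where
\begin{equation}\label{pn}
 \eta(v)=\sum_{\ell\ge2}\sum_{m=1}^{\ell}\eta_{\ell m}(v)
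 \ \sim\ \sum_{n\ge0}P_n(\log v)\,v^n
 =1-\frac{1247}{336}v^2+4\pi v^3-\cdots
\end{equation}
and the $P_n$ are polynomials. The series in \eqref{pn} is the post-Newtonian
series.

Poisson \cite{Poi} computed it through $n=3$, and Tagoshi and Sasaki \cite{TS}
through $n=8$, including the first logarithms. Mano, Suzuki, and Takasugi
\cite{MST} gave an algorithm for all orders, based on a renormalized angular
momentum $\nu$, and Fujita \cite{Fuj} carried the expansion to $n=44$; see
\cite{ST} for a review. Futamase and Schutz \cite{FS} argued that post-Newtonian
approximations are asymptotic to general relativity, and the lack of any
knowledge of their convergence is discussed by Will \cite{Will}. For \eqref{pn}
both possibilities have been considered. Damour, Iyer, and Sathyaprakash
\cite{DIS} based their resummation on a singularity at the light ring
$v=1/\sqrt3$, which suggests that value as the radius of convergence, whereas
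Yunes and Berti \cite{YB} treated the series as an asymptotic one and studied its
optimal truncation numerically. Fujita and Tagoshi \cite{FT} found numerically
that $\nu$ leaves the real axis at integer and half-integer values as the
frequency grows. Castro, Lapan, Maloney, and Rodriguez \cite{CLMR} studied black
hole scattering through monodromy data, and Ivanov, Li, Parra-Martinez, and Zhou
\cite{ILPZ} used $\nu$ to resum logarithms in a fixed multipole. We know of no
earlier proof of either convergence or divergence of \eqref{pn}.

Our results on the single multipoles, on their sum, and on truncation are as
follows.

\begin{theorem}[The individual multipoles]\label{thm:modes}
There are constants $c,C>0$ such that, for all $\ell\ge2$ and $1\le m\le\ell$,
\[
 \eta_{\ell m}(v)=v^{2\ell-4}U_{\ell m}(v,v\log v)\qquad(0<v<c\ell^{-1/6}),
\]
where $U_{\ell m}(v,\zeta)$ is holomorphic and bounded by $C^\ell$ for
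$|v|<c\ell^{-1/6}$, $|\zeta|<1/2$. For each fixed real $L$, the radius of
convergence $R_\ell$ of the Taylor series of $v\mapsto U_{\ell\ell}(v,vL)$
satisfies
\[
 R_\ell^{-6}=\frac{15}2\,\ell+\frac{17}{16}+O(1/\ell)\qquad(\ell\to\infty).
\]
\end{theorem}

\begin{theorem}[Divergence at every velocity]\label{thm:div}
For every real $L$,
\[
 \limsup_{n\to\infty}|P_n(L)|^{1/n}=\infty .
\]
In particular, for every $v>0$ the terms $P_n(\log v)v^n$ of the post-Newtonian
series are unbounded.
\end{theorem}

\begin{theorem}[Growth and truncation]\label{thm:trunc}
For every real $L$ there is $C_L$ such that $|P_n(L)|\le C_L^n\,n^{n/6}$ for all
$n\ge1$. There are constants $c,C>0$ such that, for all sufficiently small $v>0$
and $N=\lfloor cv^{-6}\rfloor$,
\[
 \Bigl|\eta(v)-\sum_{n\le N}P_n(\log v)\,v^n\Bigr|\le C\,2^{-N}.
\]
\end{theorem}

The choice $L=0$ in Theorem~\ref{thm:div} shows that the nonlogarithmic terms
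already form a divergent series. The singular part of the multipole of degree
$\ell$ is smaller than the multipole itself by a factor of order $v^{4\ell}$, so
there is no conflict with the regular behavior of the known coefficients. The
theorems concern the test-mass limit only, and we do not prove that the exponent
$1/6$ in the growth bound is sharp.

The argument has four parts, and the first two adapt ideas that Hu and Wu
\cite{HW} introduced for the elliptic Lagrange triangle. First, they obtained
convergent power--log expansions near collision by multiplying a transfer matrix
by a power of its annular monodromy and treating the logarithm as an independent
variable \cite[Section~5]{HW}. We do this on the annulus between the horizon and
the wave zone, uniformly in $\ell$, and follow the construction out to the
points where the logarithm of the monodromy becomes singular. Second, to show
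that the singularity is really present, we factor the monodromy across the two
interior singular points and compare local solutions on the real segment between
them, as in \cite[Appendix~A]{HW} and \cite{HW2}. Here these points are the
curvature singularity and the horizon; the monodromy at the former was also used
by Motl and Neitzke \cite{MN} to compute quasinormal frequencies. Third, a
divisibility argument separates the singularity of the mode $(\ell,\ell)$ from
those of all comparable modes whenever $120\ell+17$ is prime. Fourth, a
uniqueness argument of Watson's type shows that a convergent series would force
the singularities to cancel.

Section~\ref{sec:annulus} states the flux formula and estimates the two boundary
solutions for complex $v$. Section~\ref{sec:mono} constructs the power--log
expansions and proves Theorem~\ref{thm:trunc}. Section~\ref{sec:res} evaluates
the first singularity and completes Theorem~\ref{thm:modes}, and
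Section~\ref{sec:div} proves Theorem~\ref{thm:div}. The lower bound obtained from
the two-point factorization is proved in Appendix~\ref{app}.

\section{Mode amplitudes and the near-zone annulus}\label{sec:annulus}

Put $\Lambda=\ell+\frac12$, $z=\omega r$, and $\epsilon=|\omega|/\Lambda$. The
velocity is now complex and comes with a value of its logarithm:
\[
 0<|v|\le v_0,\qquad |\im\log v|\le4,\qquad \log\omega=\log(2m)+3\log v .
\]
Thus $\epsilon\le2|v|^3$, and $\epsilon\ge|v|^3$ if $m=\ell$. The letters $c,C$
denote positive constants, independent of $\ell,m,v$, that may change from line
to line, and the symbols $O$ and $\asymp$ are uniform in the same sense. We
shall decrease $v_0$ finitely many times, which does not affect these constants.

With $t=\log r$ and $X=(r/f)^{1/2}Y$, equation \eqref{rw} becomes
\begin{equation}\label{Y}
 \ddot Y=QY,\qquad Q=\frac{\Lambda^2}{f}-\frac{z^2}{f^2}+Q_2,\qquad
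 Q_2=-\frac{17}{4(r-1)}-\frac1{4(r-1)^2},
\end{equation}
where dots denote $d/dt$. The Wronskian
$W=f(X_1X_2'-X_1'X_2)=Y_1\dot Y_2-\dot Y_1Y_2$ of two solutions is constant.

\subsection{The flux formula}

Let $X^{\rm in}$ be a nonzero solution of the form $(r-1)^{-i\omega}$ times a
function holomorphic at $r=1$. Let $X^{\rm up}$ be the solution with
\[
 X^{\rm up}\sim e^{iz}(z/\Lambda)^{i\omega}\qquad
 (z\to\infty,\ \im(t+\log\omega)=\pi/2).
\]
It is holomorphic in $\log\omega$, and for $\omega>0$ it is the outgoing wave of
unit amplitude \cite[Chapter~7]{Olv}. Write $A$ and $B$ for the corresponding
solutions of \eqref{Y}, and put $W_0=W(A,B)$.

We take the following formula from \cite{Poi,TS}; see also \cite{ST}. Let
\[
 \mathsf T=\lambda(\lambda-2)-6i\omega,\qquad
 R=r^2f\,(f\partial_r+i\omega)\,f^{-1}(f\partial_r+i\omega)\,(rX^{\rm in}).
\]
In the present units and normalization, for real $v$,
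\begin{equation}\label{flux}
 \eta_{\ell m}=\frac{20\pi m^2}{(1-3v^2)|\mathsf T|^2}
 \left|\frac{k_0R+k_1rR'+k_2r^2R''}{r\,W_0}\right|^2_{r=r_0},
\end{equation}
where $f_0=1-2v^2$ and
\begin{align*}
 k_0&=-\beta_0-2iv\beta_1\Bigl(1+\frac{imv}{2f_0}\Bigr)
      +\frac{imv^3\beta_2}{f_0^2}\Bigl(1-v^2+\frac{imv}2\Bigr),\\
 k_1&=iv\beta_1-v^2\beta_2\Bigl(1+\frac{imv}{f_0}\Bigr),\qquad
 k_2=\tfrac12v^2\beta_2 .
\end{align*}
Here $\beta_0=\frac12\sqrt{\lambda(\lambda-2)}\,{}_0Y_{\ell m}$,
$\beta_1=\sqrt{\lambda-2}\,{}_{-1}Y_{\ell m}$, and $\beta_2={}_{-2}Y_{\ell m}$,
with the spin-weighted spherical harmonics evaluated at $(\pi/2,0)$. Formula
\eqref{flux} enters only through the next lemma, which does not depend on the
sign conventions for these harmonics.

\begin{lemma}[Structure of the source]\label{lem:source}
Put $t_0=-2\log v-\log2$. For real $v$ one has $\eta_{\ell m}=|Z|^2$, where
\[
 Z=\frac{S[A]}{vW_0},\qquad S[Y]=s_0(v)Y(t_0)+s_1(v)\Lambda^{-1}\dot Y(t_0),
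\]
and $s_0,s_1$ are holomorphic and bounded by $C\ell^C$ for $|v|\le1/10$. If
$m=\ell$, there is a number $s$, independent of $v$, with
\[
 |s|\ge c\ell^{-C},\qquad |s_0-s|+|s_1|\le C|s|\,(|v|+\ell^{-1}).
\]
\end{lemma}
\begin{proof}
With $\vartheta=r\partial_r$ we have
$R/r=f(f\vartheta+iz)f^{-1}\bigl(f(\vartheta+1)+iz\bigr)X$. Use \eqref{rw} to
express $R/r$, $R'$, and $rR''$ through $X$ and $\vartheta X$. The coefficients
are polynomials in $\lambda,z,1/r,1/f$, and at the orbit $z=mv$, $1/r=2v^2$, and
$(r/f)^{1/2}=v^{-1}(2f_0)^{-1/2}$. Since $|\mathsf T|\asymp\ell^4$ and
$|{}_sY_{\ell m}|^2\le(2\ell+1)/(4\pi)$, the first assertion follows.

For $m=\ell$, the identity
$|{}_sY_{\ell\ell}(\pi/2,0)|^2=\frac{2\ell+1}{4\pi}\binom{2\ell}{\ell+s}4^{-\ell}$
gives $|\beta_j|\asymp\ell^{9/4-j}$. Hence $k_0=-\beta_0(1+O(|v|))$ and
$k_j=O(|v\beta_0|\ell^{-j})$ for $j=1,2$. At the orbit, with
$\|X\|=|X|+\Lambda^{-1}|\vartheta X|$, the same reduction gives
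\[
 R/r=\Lambda^2X+O\bigl(\Lambda^2(|v|+\ell^{-1})\|X\|\bigr),\qquad
 r^{j-1}R^{(j)}=O(\Lambda^{2+j}\|X\|).
\]
The term $-\beta_0\Lambda^2X$ therefore dominates, which is the second assertion.
\end{proof}

\subsection{The two boundary solutions}

For a nonzero solution $Y$ write $u=\dot Y/Y$. Let $p$ be a nonvanishing
holomorphic function along a path, and put $\xi=(p-u)/(p+u)$, regarded as a point
of the Riemann sphere. Call the path \emph{admissible} for $p$ if along it
\begin{equation}\label{adm}
 2|Q-p^2|+|\dot p|\le\tfrac15|p|^2,\qquad \re(p\,dt)\ge\tfrac12|p\,dt| .
\end{equation}

\begin{lemma}[An invariant disk]\label{lem:disk}
If $|\xi|\le1$ at the start of an admissible path, then
$|\xi|\le\frac15+\frac45\exp(-\int|p\,dt|)$ at its end.
\end{lemma}
\begin{proof}
The equation $\dot u=Q-u^2$ gives
\[
 \dot\xi=-2p\xi-\frac{(1+\xi)^2}{2p}(Q-p^2)+\frac{1-\xi^2}{2p}\,\dot p .
\]
By \eqref{adm}, $d|\xi|\le(\frac15-|\xi|)|p\,dt|$ as long as $|\xi|\le1$.
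\end{proof}

\begin{lemma}[Uniform dichotomy]\label{lem:size}
There is a constant $K$ such that $A$ and $B$ have no zeros in
\[
 D=\{t:\ K\le|r|\le1/(K\epsilon),\ |\im t|\le15\}.
\]
Normalized by $A(\log K)=1$, the solution $A$ is holomorphic and single-valued in
$\omega$. On $D$ we have $\re u_A\ge2\Lambda/5$, $\re u_B\le-2\Lambda/5$, and
\begin{gather}
 |u_A-\Lambda|+|u_B+\Lambda|\le C\Lambda\bigl(|r|^{-1}+\epsilon^2|r|^2\bigr),
 \label{logder}\\
 |A|=e^{O(\ell)}|r|^{\Lambda},\qquad
 |B|=e^{O(\ell)}\epsilon^{-\ell}|r|^{-\Lambda},\qquad
 |W_0|=e^{O(\ell)}\epsilon^{-\ell}. \label{size}
\end{gather}
\end{lemma}
\begin{proof}
Take $p_A=\Lambda f^{-1/2}$ and $p_B=-(\Lambda^2-z^2)^{1/2}$. For $K_1$ large,
both satisfy the first inequality in \eqref{adm} on
$K_1\le|r|\le1/(K_1\epsilon)$, and there $p_A/\Lambda$ and $-p_B/\Lambda$ are
within $1/100$ of $1$. The function $p_B$ also satisfies that inequality on the
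ray $z\in i\mathbb R_+$, $|r|\ge K_1$, because on this ray
\[
 |\dot p_B|/|p_B|^2\le2/(3\sqrt3\,\Lambda)<0.16,\qquad
 |Q-p_B^2|\le C|p_B|^2/|r| .
\]

We first show that $|\xi_A|\le1$ at $r=K_1$, where $\xi_A$ is formed with $p_A$.
The Frobenius solution at the horizon is meromorphic in $\omega$, so the line it
spans is holomorphic in $\omega$. By continuity this line is invariant under the
monodromy around $r=1$ for every $\omega$. Put $r=\cosh^2(\sigma/2)$. Then $u_A$
is even in $\sigma$, while $p_A=\Lambda\coth(\sigma/2)$ is odd and
$p_A\,dt=\Lambda\,d\sigma$. Consider the polygonal path in the $\sigma$-plane that
passes through $-1,i,1$ and continues along the real axis to $r=K_1$. On it
$|p_A|\ge c\Lambda$, $|\dot p_A|\le C\Lambda$, and
$|Q-p_A^2|\le C+CK_1^2|\omega|^2$, with $c,C$ independent of $K_1$. It is
therefore admissible if $\ell$ exceeds an absolute constant and $v_0$ is small.
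Parity gives $\xi_A(-1)=1/\xi_A(1)$. If $|\xi_A(1)|\ge1$, then $|\xi_A(-1)|\le1$,
and Lemma~\ref{lem:disk} gives the contradiction $|\xi_A(1)|<1$. Hence
$|\xi_A|<1$ at $\sigma=1$, and so also at $r=K_1$.

For the finitely many remaining $\ell$, the solution $X^{\rm in}$ at $\omega=0$ is
a polynomial of degree $\ell+1$, by \eqref{frob} below. Thus $u_A>0$ at $r=K_1$
if $K_1$ is large, which means $|\xi_A|<1$. This persists for small $\omega$.

For $B$, the prescribed asymptotics give $\xi_B\to0$ at infinity. Traversing the
ray inward gives $|\xi_B|\le1/5$ on all of it. Now let $K=e^{40}K_1$. Every point
of $D$ is reached from $t=\log K_1$ by a segment admissible for $p_A$. It is also
reached from the point of the ray with $|r|=1/(K_1\epsilon)$ by a segment
admissible for $p_B$. These segments have length at least $40$, so
$|\xi_A|,|\xi_B|\le1/3$ on $D$. Thus $u_A/p_A$ and $u_B/p_B$ lie in the disk with
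diameter $[1/2,2]$. This proves the absence of zeros, the bounds on the real
parts, and $|u_A|,|u_B|\le3\Lambda$.

The difference $w=u_A-\Lambda$ satisfies
\[
 \dot w+(u_A+\Lambda)w=Q-\Lambda^2
 =O\bigl(\Lambda^2(|r|^{-1}+\epsilon^2|r|^2)\bigr),\qquad
 \re(u_A+\Lambda)\ge\tfrac75\Lambda\ge\tfrac72 .
\]
Integration along horizontal lines from the left edge of $D$ gives \eqref{logder}
for $A$. Integration from the right edge gives it for $B$. The right-hand side of
\eqref{logder} has integral $O(\Lambda)$ along horizontal and vertical segments
of $D$, which yields the estimate for $|A|$.

To fix the size of $B$, compare it on the ray $z=is$, $s\ge\Lambda/K$, with
$E=r^{-1/2}e^{iz}(z/\Lambda)^{i\omega}$. Here $u_E=iz+i\omega-\frac12$ and
$\dot u_E+u_E^2-Q=O(\Lambda^2)$. The difference $w=u_B-u_E$ tends to zero at
infinity and satisfies $\dot w+(u_B+u_E)w=O(\Lambda^2)$ with
$\re(u_B+u_E)\le-s/2$. Hence $|w|\le C\Lambda^2/s$ and
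$\int_{\Lambda/K}^\infty|w|\,ds/s=O(\Lambda)$. At $s=\Lambda/K$ we obtain
$|B|=e^{O(\ell)}|E|=e^{O(\ell)}\epsilon^{1/2}$, and \eqref{logder} gives the
estimate for $|B|$. Finally, $W_0=AB(u_B-u_A)$ and $|u_B-u_A|\asymp\Lambda$.
\end{proof}

For small $v_0$ the segment $t_0+i[-\pi,2\pi]$ lies in $D$. On it, \eqref{logder}
reads
\begin{equation}\label{orbit}
 u_A=\Lambda(1+O(|v|^2)),\qquad u_B=-\Lambda(1+O(|v|^2)).
\end{equation}
Lemma~\ref{lem:source} and \eqref{size} give
\begin{equation}\label{Zbound}
 |Z|\le C^\ell|v|^{\ell-2};\qquad
 |Z|\ge C^{-\ell}|v|^{\ell-2}\quad\text{if $m=\ell$ is large}.
\end{equation}

\section{Annular monodromy and the multipole expansions}\label{sec:mono}

Define $(\M Y)(t)=-Y(t+2\pi i)$. This is the monodromy of $X$ along a large
positive circle. It has determinant one and depends only on $\omega$, not on the
choice of $\log\omega$. Write
\[
 \M A=aA+bB,\qquad \M B=b'A+dB,\qquad ad-bb'=1 .
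\]

\subsection{The exponent and its resonances}

\begin{lemma}[The monodromy is nearly diagonal]\label{lem:mono}
One has
\begin{equation}\label{offdiag}
 |bB/A|\le C^\ell|r|^{-2\Lambda}\ \text{ on }D,\qquad
 |b'|\le C^\ell\epsilon^{\ell+1},\qquad |bb'|\le C^\ell|v|^{6\Lambda}.
\end{equation}
Moreover $a=e^{2\pi i\alpha}$, where $\alpha$ is holomorphic in $\log v$ and
$|\alpha|\le C\Lambda|v|^2$. For large $\ell$,
\begin{equation}\label{wkb}
 |\alpha-\Lambda\Pi(y,\Lambda^{-1})|\le C\ell^{-7},\qquad y=\omega^2/\Lambda^2,
\end{equation}
where $\Pi$ is a holomorphic germ at the origin with real coefficients and
\[
 \Pi(y,\Lambda^{-1})=-\frac{15}{16}\,y-\frac{1155}{1024}\,y^2
 +O\bigl(|y|^3+|y|\Lambda^{-2}\bigr).
\]
\end{lemma}
\begin{proof}
Evaluating $bW_0=W(A,\M A)$ at the left edge of $D$ gives $|bW_0|\le C^\ell$.
Evaluating $b'W_0=W(\M B,B)$ at the right edge gives $|b'W_0|\le C^\ell\epsilon$.
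Together with \eqref{size}, these prove \eqref{offdiag}. Since
$e^{2\pi i\Lambda}=-1$,
\[
 a=\frac{\M A-bB}{A}(t_0)
 =\exp\int_{t_0}^{t_0+2\pi i}(u_A-\Lambda)\,dt+O(C^\ell|v|^{4\Lambda}).
\]
By \eqref{orbit} the integral is $O(\Lambda|v|^2)$. We may therefore define
$\alpha$ as this integral divided by $2\pi i$, plus a holomorphic correction of
size $O(C^\ell|v|^{4\Lambda})$.

For \eqref{wkb}, define $u_0=(f^{-1}-yr^2f^{-2})^{1/2}$ and
\[
 2u_0u_j=-\dot u_{j-1}-\sum_{0<i<j}u_iu_{j-i}+\delta_{j2}Q_2\qquad(j\ge1).
\]
Each $u_j$ is a holomorphic function of $(1/r,\,yr^2)$ on a fixed bidisk, with
real coefficients, and it vanishes at the origin for $j\ge1$. The sum
$\tilde u=\sum_{j=0}^7\Lambda^{1-j}u_j$ satisfies
$\dot{\tilde u}+\tilde u^2-Q=O(\Lambda^{-6})$ on $D$. For large $\ell$ we have
$\re(u_A+\tilde u)\ge\Lambda$, so horizontal integration gives
\[
 |u_A-\tilde u|\le C\Lambda(K/|r|)^\Lambda+C\Lambda^{-7}.
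\]
Thus \eqref{wkb} holds with $1+\Pi$ equal to the constant term of the Laurent
series of $\tilde u/\Lambda$ in $r$. The function $u_1=-\dot u_0/(2u_0)$
contributes nothing, and the $u_j$ with $j\ge2$ contribute $O(|y|\Lambda^{-2})$.
The constant term of $u_0$ is
\[
 \sum_{k\ge0}\binom{1/2}{k}\frac{(k+\frac12)_{2k}}{(2k)!}(-y)^k
 =1-\frac{15}{16}y-\frac{1155}{1024}y^2-\cdots,
\]
where $(\cdot)_{2k}$ is the rising factorial.
\end{proof}

Fix a small constant $c_0$ and a large $\ell_0$. For $\ell\ge\ell_0$ and integers
$0<|j|\le c_0\ell$, let $y_j$ be the unique small solution of $\Lambda\Pi=-j/2$.
It is real and increasing in $j$, and $y_j/j\asymp1/\ell$. We use the variable
$x=v^{-6}$, so that $y=4m^2/(\Lambda^2x)$. The \emph{resonant disks} of the mode
$(\ell,m)$ are the closed disks
\[
 \Delta_{\ell mj}=\{|x-x_{\ell mj}|\le\ell^{-5}\},\qquad
 x_{\ell mj}=\frac{4m^2}{\Lambda^2y_j}.
\]
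Modes with $\ell<\ell_0$ have no resonant disks. The centers are real and satisfy
$|x_{\ell mj}|\le C\ell$, and there are at most $C\ell^2$ disks of degree $\ell$.
For fixed $j$, the root $y_j$ is holomorphic in $1/\Lambda$, and
\begin{equation}\label{yj}
 y_j=\frac{8j}{15\Lambda}\Bigl(1-\frac{77j}{120\Lambda}+O(\Lambda^{-2})\Bigr).
\end{equation}
In particular, for some real constant $\beta$,
\begin{equation}\label{x1}
 x_{\ell m1}=\frac{15\,m^2}{2\,\Xi(\ell)},\qquad
 \Xi(\ell)=\ell-\frac{17}{120}+\frac\beta\ell+O(\ell^{-2}).
\end{equation}

Call $v$ \emph{nonresonant} for $(\ell,m)$ if $|x-x_{\ell mj}|>\frac12\ell^{-5}$
for every $j$. In that case
\begin{equation}\label{nonres}
 \dist(2\alpha,\Z\setminus\{0\})\ge c\ell^{-6}.
\end{equation}
Indeed, $|y-y_j|=|y_j|\,|x-x_{\ell mj}|/|x|\ge c\ell^{-7}$, so
$|2\Lambda\Pi+j|\ge c\ell^{-6}$, and \eqref{wkb} applies once $\ell_0$ is large.
The integers $|j|>c_0\ell$ are out of reach for small $v_0$. For $\ell<\ell_0$ we
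decrease $v_0$ until $|\alpha|\le1/8$.

\subsection{The logarithm as an independent variable}

Put $\tau=\frac12\operatorname{tr}\M$ and $\N=\M-\tau I=\frac12(\M-\M^{-1})$. Then
\[
 \tau=\cos2\pi\alpha+\frac{bb'}{2a},\qquad
 \frac{a-d}2=i\sin2\pi\alpha-\frac{bb'}{2a},\qquad \N^2=(\tau^2-1)I .
\]
Let $v$ be nonresonant. We have $|\sin\pi w|\ge2\dist(w,\Z)$ for complex $w$, and
\[
 |\cos2\pi\delta-\cos2\pi\alpha|=2|\sin\pi(\delta-\alpha)\sin\pi(\delta+\alpha)| .
\]
By \eqref{offdiag}, the equation $\cos2\pi\delta=\tau$ therefore has a solution
with $|\delta-\alpha|\le C^\ell|v|^{3\Lambda}$. The same identity and
\eqref{nonres} then give
\begin{equation}\label{delta}
 |\delta^2-\alpha^2|\le C^\ell|v|^{6\Lambda}.
\end{equation}
By \eqref{nonres}, the number $\delta^2$ is determined by the requirement that
$\delta$ lie within $C\ell^{-7}$ of $\Lambda\Pi$, or within $1/4$ of zero if
$\ell<\ell_0$. Thus $\delta^2$ is single-valued in $v$, and it is holomorphic by
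the implicit function theorem. Up to the usual symmetries, $\ell+\delta$ is the
renormalized angular momentum of \cite{MST}.

The operator $\G=\delta\,\N/(i\sin2\pi\delta)$ is likewise holomorphic and
single-valued. It satisfies $\G^2=\delta^2I$, so
\begin{equation}\label{exp}
 e^{\kappa\G}=\cosh(\kappa\delta)\,I+\frac{\sinh\kappa\delta}{i\sin2\pi\delta}\,\N,
 \qquad e^{2\pi i\G}=\M .
\end{equation}
For a complex parameter $L$ define
\begin{equation}\label{Zhat}
 \widehat Z(v,L)=\frac{S[e^{-2\kappa\G}A]}{v\,W(A,e^{3\kappa\G}B)},\qquad
 \kappa=L-\log v .
\end{equation}
Write $F^\sharp(v,L)=\overline{F(\bar v,\bar L)}$, with $\log\bar v=\overline{\log v}$,
and put $g_{\ell m}=\widehat Z\widehat Z^\sharp$. For real nonresonant $v$ we have
$g_{\ell m}(v,\log v)=\eta_{\ell m}(v)$.

\begin{proposition}[Regularized amplitudes]\label{prop:frozen}
For nonresonant $v$ and $|vL|\le1/2$, the functions $\widehat Z$ and $g_{\ell m}$
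are holomorphic and single-valued in $(v,L)$, and
\begin{equation}\label{gbound}
 |g_{\ell m}(v,L)|\le C^\ell|v|^{2\ell-4}.
\end{equation}
With $Z_1=b\,S[B]/(vW_0)$, one has $|Z_1|\le C^\ell|v|^{5\ell}$ and
\begin{equation}\label{expand}
 \widehat Z=e^{\kappa\alpha}Z
 +i\,e^{3\kappa\alpha}\frac{\sinh2\kappa\alpha}{\sin2\pi\alpha}\,Z_1
 +O(C^\ell|v|^{7\ell-2}).
\end{equation}
In particular,
\begin{equation}\label{greg}
 g_{\ell m}=g^0_{\ell m}+O(C^\ell|v|^{6\ell-4}),\qquad
 g^0_{\ell m}=e^{\kappa(\alpha+\alpha^\sharp)}ZZ^\sharp,
\end{equation}
where $g^0_{\ell m}$ is holomorphic in $\log v$ at resonant velocities as well.
\end{proposition}
\begin{proof}
Increasing $\log v$ by $2\pi i$ decreases $t_0$ by $4\pi i$ and increases
$\log\omega$ by $6\pi i$. Hence $S$ is replaced by $S\circ\M^{-2}$, and the
normalization of $X^{\rm up}$ shows that $B$ is replaced by $\M^3B$. At the same
time $\kappa$ decreases by $2\pi i$. By \eqref{exp} these changes cancel in
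\eqref{Zhat}.

Let $|\kappa'|\le3/|v|$, so that $|\kappa'\alpha|\le C\ell$. The two coefficients
of $e^{\kappa'\G}$ in \eqref{exp} are functions of $\delta^2$. Between $\alpha^2$
and $\delta^2$, \eqref{nonres} bounds them by $C^\ell|v|^{-1}$ and their
derivatives by $C^\ell|v|^{-3}$. By \eqref{delta}, replacing $\delta$ by $\alpha$
changes them by $O(C^\ell|v|^{6\ell})$. Since $\N A=\frac{a-d}2A+bB$ and
$\N B=b'A-\frac{a-d}2B$, we obtain
\begin{align*}
 e^{\kappa'\G}A&=\bigl(e^{\kappa'\alpha}+O(C^\ell|v|^{6\ell})\bigr)A
 +\Bigl(\frac{\sinh\kappa'\alpha}{i\sin2\pi\alpha}+O(C^\ell|v|^{6\ell})\Bigr)bB,\\
 W(A,e^{\kappa'\G}B)&=\bigl(e^{-\kappa'\alpha}+O(C^\ell|v|^{6\ell})\bigr)W_0 .
\end{align*}
The last expression is nonzero for small $v_0$. The bound on $Z_1$ follows from
\eqref{size} and \eqref{offdiag}. Taking $\kappa'=-2\kappa$ and $\kappa'=3\kappa$
proves \eqref{expand}. Its second term is $O(C^\ell|v|^{5\ell-1})$, so
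\eqref{Zbound} gives \eqref{gbound} and \eqref{greg}.
\end{proof}

Every $v$ with $0<|v|<c\ell^{-1/6}$ is nonresonant. By \eqref{gbound}, the function
\[
 U_{\ell m}(v,\zeta)=v^{4-2\ell}g_{\ell m}(v,\zeta/v)
\]
is bounded by $C^\ell$ there for $|\zeta|<1/2$, so it extends holomorphically
across $v=0$. This proves the first assertion of Theorem~\ref{thm:modes}. Since
$\eta_{\ell m}\le C^\ell v^{2\ell-4}$ for all $0<v\le v_0$ by \eqref{Zbound}, the
asymptotic expansion \eqref{pn} holds. By uniqueness of such expansions, its
coefficients are the finite sums
\begin{equation}\label{Pn}
 P_n(L)=\sum_{2\ell-4\le n}\ \sum_{m=1}^\ell\,[v^n]\,g_{\ell m}(v,L),
\end{equation}
where $[v^n]$ denotes the Taylor coefficient at fixed $L$.

\begin{lemma}[Truncation]\label{lem:trunc}
There is $c_1>0$ such that, for small complex $v$, $|vL|<1/4$, and
$N=\lfloor c_1|v|^{-6}\rfloor$,
\[
 \Bigl|\sum_{2\ell-4\le N}\sum_m g_{\ell m}(v,L)-\sum_{n\le N}P_n(L)v^n\Bigr|
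 \le C\,2^{-N}.
\]
The sum of the bounds \eqref{gbound} over all modes with $2\ell-4>N$ is also
$O(2^{-N})$.
\end{lemma}
\begin{proof}
For small $c_1$, every mode with $2\ell-4\le N$ is holomorphic on the closed disk
of radius $2|v|$. By \eqref{gbound}, the sum of these modes is bounded there by a
constant. By \eqref{Pn}, its Taylor coefficients up to order $N$ are the
$P_n(L)$. Cauchy's estimate gives the first assertion, and the second is a
geometric series.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trunc}]
Cauchy's estimate in \eqref{Pn}, on a circle of radius $c_Ln^{-1/6}$, gives the
growth bound. For the truncation bound, apply Lemma~\ref{lem:trunc} with
$L=\log v$ and use \eqref{Zbound} for the modes with $2\ell-4>N$.
\end{proof}

\section{The first resonance of the sectoral mode}\label{sec:res}

From now on $L$ is a fixed real number, constants may depend on it, and
$v=x^{-1/6}$ is the principal branch. In this section $m=\ell$ is large and
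\[
 x_\ell:=x_{\ell\ell1}=\frac{15}2\ell+\frac{17}{16}+O(1/\ell).
\]
For $|x-x_\ell|\le1$ we have $|v|\asymp\ell^{-1/6}$ and
$\kappa=\frac16\log\ell+O(1)$. Call a quantity \emph{negligible} if it is
$O(\ell^{-c\ell})$ for some $c>0$. A negligible quantity remains so when
multiplied by $C^\ell$.

\begin{proposition}[A nonvanishing period]\label{prop:period}
For all sufficiently large $\ell$,
\[
 \Bigl|\oint_{\partial\Delta_{\ell\ell1}}g_{\ell\ell}\,dx\Bigr|
 \ge C^{-\ell}\ell^{-\ell}.
\]
\end{proposition}

The flux is a squared modulus, so this period is essentially the real part of a
residue. We need both the size and the phase of that residue. They are carried by
the quadratic form
\[
 \mathfrak q(Y)=-iW(Y,\N Y)=-iW(Y,\M Y).
\]

\begin{lemma}[Size and phase at resonance]\label{lem:phase}
The function $\alpha+\frac12$ has exactly one zero $x'$ in $\Delta_{\ell\ell1}$,
and it is simple and interior. There is a real $x''$ such that $x'-x''$ and
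$\alpha(x'')+\frac12$ are negligible. At $x''$,
\[
 \mathfrak q(A)/A(t_0)^2=(1+o(1))\rho,\qquad
 \rho\in\mathbb R,\quad |\rho|\ge C^{-\ell}v^{4\Lambda}.
\]
\end{lemma}
\begin{proof}
By \eqref{wkb} and Cauchy's estimate, $\alpha(x_\ell)=-\frac12+O(\ell^{-7})$ and
\begin{equation}\label{alphaprime}
 \frac{d\alpha}{dx}=\frac{1+o(1)}{2x_\ell}\qquad(|x-x_\ell|\le\tfrac12).
\end{equation}
This gives the zero $x'=x_\ell+O(\ell^{-6})$. It also gives a real point
$x''=x_\ell+O(\ell^{-6})$ at which $\re\alpha=-\frac12$.

For real $x$ near $x_\ell$, the map $Y^*(t)=\overline{Y(\bar t)}$ preserves
solutions and $(\M Y)^*=\M^{-1}Y^*$. Hence
$\overline{\mathfrak q(Y)}=\mathfrak q(Y^*)$. Write $A^*=\gamma A+\gamma'B$.
Evaluation at $t=\log K$ gives $|\gamma'W_0|=|W(A,A^*)|\le C\Lambda$. By
\eqref{size}, $\gamma'B/A$ is negligible on $t_0+i[-\pi,\pi]$. Evaluation at the
real point $t_0$ then shows that $\gamma-\overline{A(t_0)}/A(t_0)$ is negligible.
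Since $|A(t_0+\pi i)|=|A^*(t_0-\pi i)|$, the modulus of
$A(t_0+\pi i)/A(t_0-\pi i)$ differs negligibly from one. By \eqref{offdiag}, this
quotient differs negligibly from $-a$. Thus $\im\alpha$ is negligible. It follows
that $\alpha(x'')+\frac12$ is negligible, and by \eqref{alphaprime} so is
$x'-x''$.

At $x''$ both $a+1$ and $d+1$ are negligible. Expanding the quadratic form gives
\[
 \overline{\mathfrak q(A)}=\mathfrak q(A^*)
 =\gamma^2\mathfrak q(A)+i\gamma(\gamma'W_0)(a-d)+i(\gamma'W_0)^2\,b'/W_0 .
\]
The last two terms are negligible, by \eqref{size} and \eqref{offdiag}. On the
other hand $|\mathfrak q(A)|\ge C^{-\ell}$ by Lemma~\ref{lem:lower}, because
$\omega\asymp\ell^{1/2}$. So $\mathfrak q(A)/A(t_0)^2$ equals its conjugate times
$1+o(1)$. The bound on its modulus follows from \eqref{size}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:period}]
On the boundary circle, \eqref{expand} gives
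\[
 g_{\ell\ell}=g^0_{\ell\ell}+T+T^\sharp+O(C^\ell|v|^{8\ell-4}),\qquad
 T=\frac{F}{\sin2\pi\alpha},
\]
where
\[
 F=i\,e^{\kappa\alpha^\sharp+3\kappa\alpha}\sinh(2\kappa\alpha)\,Z_1Z^\sharp .
\]
The function $F$ is holomorphic and $O(C^\ell\ell^{-\ell})$ for $|x-x_\ell|\le1$.
The integral of $g^0_{\ell\ell}$ vanishes, and the only pole of $T$ in the disk
is $x'$. Consequently
\begin{equation}\label{residue}
 \frac1{2\pi i}\oint g_{\ell\ell}\,dx
 =-\frac1\pi\re\frac{F(x')}{(d\alpha/dx)(x')}+O(C^\ell\ell^{-4\ell/3}).
\end{equation}
By Cauchy's estimate, $F(x')-F(x'')$ is a negligible multiple of $\ell^{-\ell}$.

At $x''$, Lemma~\ref{lem:source} and \eqref{orbit} give
$S[B]/S[A]=(1+o(1))B(t_0)/A(t_0)$ and $W_0=-2\Lambda(1+o(1))A(t_0)B(t_0)$. Since
$bW_0=i\mathfrak q(A)$, it follows that
\[
 \frac{iZ_1}{Z}=(1+o(1))\frac{\mathfrak q(A)}{2\Lambda A(t_0)^2},\qquad
 F(x'')=-(1+o(1))\,e^{-2\kappa}\sinh\kappa\;|Z|^2\,\frac{\rho}{2\Lambda}.
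\]
Here $\kappa$ is real and $e^{-2\kappa}\sinh\kappa\asymp\ell^{-1/6}$. By
\eqref{Zbound} and Lemma~\ref{lem:phase}, $F(x'')$ is $1+o(1)$ times a real number
of modulus at least $C^{-\ell}\ell^{-\ell}$. The same is then true of $F(x')$.
Equations \eqref{alphaprime} and \eqref{residue} finish the proof.
\end{proof}

We can now complete the proof of Theorem~\ref{thm:modes}. By \eqref{yj} and the
monotonicity of $y_j$, the center $x_\ell$ has the largest modulus among the
centers of the mode $(\ell,\ell)$. Hence $R_\ell^{-6}\le x_\ell+\ell^{-5}$. If
$R_\ell^{-6}<x_\ell-\ell^{-5}$, the Taylor series would converge on a neighborhood
of $\Delta_{\ell\ell1}$. By analytic continuation its sum would equal
$g_{\ell\ell}$ on the boundary circle, contrary to
Proposition~\ref{prop:period}. Thus $R_\ell^{-6}=x_\ell+O(\ell^{-5})$.

\section{Divergence of the multipole sum}\label{sec:div}

Shrinking radii of convergence do not by themselves imply that the sum diverges,
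since the singularities of different modes might cancel. By \eqref{greg}, modes
of much larger degree are too small to do so. Those of comparable degree are
excluded by arithmetic.

\subsection{Isolated resonances}

\begin{lemma}[Separation at prime degrees]\label{lem:sep}
There are constants $\theta,c_2>0$ with the following property. If $\ell$ is large
and $120\ell+17$ is prime, then $\Delta_{\ell\ell1}$ is the only resonant disk of
degree at most $(1+\theta)\ell$ that meets the strip $|\re x-x_\ell|\le c_2/\ell$.
\end{lemma}
\begin{proof}
Take $\theta<1/2$, and suppose that $\ell'\le(1+\theta)\ell$ and
$|x_{\ell'm'j}-x_\ell|\le1$. Centers with $j<0$ are negative, and by \eqref{yj}
those with $j\ge2$ are at most $(\frac{15}4+o(1))(1+\theta)\ell$. Hence $j=1$.
Since $x_{\ell'm'1}\le x_{\ell'}$, formula \eqref{x1} also gives $\ell'\ge\ell$.
The radius of the disk is then at most $\ell^{-5}$, so it suffices to show that
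its center is at distance at least $c/\ell$ from $x_\ell$, unless
$(\ell',m')=(\ell,\ell)$.

Put $\gamma_0=17/120$. By \eqref{x1},
$\ell^2/\Xi(\ell)=\ell+\gamma_0+(\gamma_0^2-\beta)/\ell+O(\ell^{-2})$. Therefore
\begin{align*}
 \tfrac2{15}\,\Xi(\ell')\,(x_{\ell'm'1}-x_\ell)
 &=m'^2-(\ell'-\gamma_0)(\ell+\gamma_0)
   -(\gamma_0^2-\beta)\frac{\ell'}\ell-\beta\frac\ell{\ell'}+O(\ell^{-1})\\
 &=\frac{J}{120^2}+O(\theta+\ell^{-1}),
\end{align*}
where
\[
 J=(120m'-17)(120m'+17)-(120\ell'-17)(120\ell+17)
\]
is an integer. Fix $\theta$ so small that the error is less than
$\frac12\,120^{-2}$ for large $\ell$. If $J\ne0$, the required separation follows.
If $J=0$, the prime $120\ell+17$ divides one of the positive integers
$120m'\pm17$. Both are less than twice this prime, so one of them equals it.
Reduction modulo $120$ excludes the minus sign. Thus $m'=\ell$, and then
$\ell'=\ell$.
\end{proof}

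By Dirichlet's theorem, infinitely many $\ell$ satisfy the hypothesis.

\subsection{Uniqueness of the sum}

We use the following classical fact \cite[Chapter~III]{Koo}. If a function $\Phi$
is bounded and holomorphic on a closed half-plane and is not identically zero,
then $\int\log|\Phi|\,(1+s^2)^{-1}ds>-\infty$, where $s$ is arclength on the
boundary line. In particular, $\Phi$ cannot decay exponentially along that line.

\begin{proof}[Proof of Theorem~\ref{thm:div}]
Suppose that $H(v)=\sum_nP_n(L)v^n$ has a positive radius of convergence. Let
$x_0$ be large. By \eqref{gbound}, the series
\[
 G(v)=\sum_{\ell\ge2}\sum_{m=1}^\ell g_{\ell m}(v,L)
\]
converges uniformly on the set of $x$ with $|x|\ge x_0$ that lie outside all
resonant disks. The disks have real centers and their radii tend to zero. Hence
$G$ is holomorphic near every nonreal point of this set.

On the same set, Lemma~\ref{lem:trunc} shows that $G$ differs from
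$\sum_{n\le N}P_n(L)v^n$ by $O(2^{-N})$, where $N=\lfloor c_1|x|\rfloor$. The
assumed convergence gives the same estimate for $H$. Thus
\[
 |G-H|\le Ce^{-c|x|}.
\]
The half-planes $\pm\im x\ge x_0$ meet no resonant disk, so $G=H$ on both. By
analytic continuation, $G=H$ whenever $\re x>x_0$ and $|\im x|\ge1$.

Choose a large $\ell$ with $120\ell+17$ prime. The diameters of all resonant disks
of degree greater than $\ell$ have sum at most
$C\sum_{\ell'>\ell}\ell'^{-3}\le C\ell^{-2}$. By Lemma~\ref{lem:sep}, there is
therefore $\varrho\in[c_2/(2\ell),c_2/\ell]$ such that the lines
$\re x=x_\ell\pm\varrho$ meet no resonant disk. Let $\Gamma$ be the boundary of the
rectangle $|\re x-x_\ell|\le\varrho$, $|\im x|\le1$. The identity $G=H$ continues
along the vertical sides from both ends, and so holds on all of $\Gamma$. Since
$H$ is holomorphic inside $\Gamma$,
\begin{equation}\label{zero}
 \sum_{\ell'\ge2}\sum_{m'=1}^{\ell'}\oint_\Gamma g_{\ell'm'}\,dx=0 .
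\end{equation}

By Lemma~\ref{lem:sep} and Cauchy's theorem, every term with
$\ell'\le(1+\theta)\ell$ vanishes except the term $(\ell,\ell)$. That term has
modulus at least $C^{-\ell}\ell^{-\ell}$, by Proposition~\ref{prop:period}. In each
remaining term we subtract $g^0_{\ell'm'}$, whose integral is zero. Since
$|v|^6\le1/\ell$ on $\Gamma$, formula \eqref{greg} bounds the sum of these terms by
\[
 \sum_{\ell'>(1+\theta)\ell}C^{\ell'}\ell^{1-\ell'}\le C^\ell\ell^{-(1+\theta)\ell}.
\]
For large $\ell$ this contradicts \eqref{zero}. The radius of convergence is
therefore zero for every real $L$, and the choice $L=\log v$ gives the last
assertion of the theorem.
\end{proof}

\appendix
\section{Factorization across the horizon and the curvature singularity}\label{app}

We show that the ingoing solution is not an eigenvector of the annular monodromy,
with an exponential lower bound.

\begin{lemma}[Lower bound for the coupling]\label{lem:lower}
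If $0<v\le v_0$ and $\omega\ge1$, then $|W(A,\M A)|\ge C^{-\ell}$.
\end{lemma}
\begin{proof}
We work with solutions of \eqref{rw}, which can be written as
\begin{equation}\label{frob}
 (\vartheta-3)(\vartheta+1)X
 =r(\vartheta^2-\vartheta-\lambda)X-\frac{\omega^2r^4}{1-r}X,
 \qquad\vartheta=r\partial_r .
\end{equation}
At the origin there is a solution $X_0=r^3+\cdots$ that is real on $(0,1)$. A
second solution is
\[
 X_1=\frac1r+\frac{\lambda-2}3+\frac{\lambda(\lambda-2)}{12}r
 +\frac{\lambda^2(\lambda-2)}{36}r^2+\cdots+n_0X_0\log r .
\]
The equation at the resonant order $r^3$ gives
$n_0=-[\lambda^2(\lambda-2)^2+36\omega^2]/144$, so $|n_0|\ge4$. Also
$W(X_1,X_0)=-4$. The local monodromy $\M_0$ at the origin therefore satisfies
\[
 W(X,\M_0X)=-\frac{\pi i}2\,n_0\,W(X,X_0)^2
\]
for every solution $X$.

Transport solutions from $r=K$ to $r=1/2$ along a fixed path that follows the real
axis except for a small semicircle around $r=1$. Let $X$ be the solution obtained
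from $A$ in this way. The monodromy $\M$ is the product of $\M_0$ and the local
monodromy at the horizon. The latter preserves $W$ and has $X$ as an eigenvector,
with eigenvalue $e^{2\pi\omega}$. For either order of the factors, we get
\begin{equation}\label{factor}
 |W(A,\M A)|=\frac\pi2\,e^{\pm2\pi\omega}|n_0|\,|W(X,X_0)|^2 .
\end{equation}
Since $\omega\le\ell$, it remains to bound $W(X,X_0)$ from below.

Write $\|X\|=|X(1/2)|+|X'(1/2)|$. On the real segment $(0,1)$,
\[
 W(X,\bar X)\,X_0=W(X_0,\bar X)\,X-W(X_0,X)\,\bar X .
\]
Because $X_0$ is real, the two Wronskians on the right have the same modulus.
Hence
\begin{equation}\label{three}
 |W(X,X_0)|\ge\frac{|W(X,\bar X)|\,\|X_0\|}{2\|X\|}.
\end{equation}
We estimate the three factors in turn. Gronwall's inequality for
$\Lambda|X|+|X'|$ along the fixed path, together with $A(\log K)=1$ and
$|u_A|\le3\Lambda$, gives $\|X\|=e^{O(\ell)}$.

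Next put $r_*=r+\log(1-r)$ for $1/2\le r<1$. Equation \eqref{rw} reads
$\partial_{r_*}^2X+\omega^2X=VX$ with $|V|\le C\Lambda^2e^{r_*}$. We have
$X=\chi X_h$ for a constant $\chi$, where
\[
 X_h(r_*)=e^{-i\omega r_*}
 +\int_{-\infty}^{r_*}\frac{\sin\omega(r_*-s)}\omega\,V(s)X_h(s)\,ds .
\]
The $n$th iterate is bounded by $(C\Lambda^2e^{r_*})^n/(n!)^2$, so
$\|X_h\|\le C^\ell$. It follows that $|\chi|\ge C^{-\ell}$, and
$|W(X,\bar X)|=2\omega|\chi|^2\ge C^{-\ell}$.

Finally, the recurrence from \eqref{frob} gives $X_0=r^3(1+O(\Lambda^2r))$ for
$r\le c\Lambda^{-2}$. On $(0,1/2]$, the quantity
$\mathcal E=(1+\Lambda\sqrt r)|X_0|+|\vartheta X_0|$ satisfies
$|\vartheta\log\mathcal E|\le C(1+\Lambda\sqrt r)$, again by \eqref{frob}.
Integration from $r=c\Lambda^{-2}$ to $r=1/2$ gives $\|X_0\|\ge C^{-\ell}$.
Substituting these bounds in \eqref{three} and \eqref{factor} proves the lemma.
\end{proof}

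\begin{thebibliography}{99}\small\raggedright

\bibitem{CLMR}
A. Castro, J. M. Lapan, A. Maloney and M. J. Rodriguez, Black hole scattering from monodromy, \emph{Class. Quantum Grav.} \textbf{30} (2013), 165005.

\bibitem{DIS}
T. Damour, B. R. Iyer and B. S. Sathyaprakash, Improved filters for gravitational waves from inspiraling compact binaries, \emph{Phys. Rev. D} \textbf{57} (1998), 885--907.

\bibitem{Fuj}
R. Fujita, Gravitational waves from a particle in circular orbits around a Schwarzschild black hole to the 22nd post-Newtonian order, \emph{Prog. Theor. Phys.} \textbf{128} (2012), 971--992.

\bibitem{FT}
R. Fujita and H. Tagoshi, New numerical methods to evaluate homogeneous solutions of the Teukolsky equation. II, \emph{Prog. Theor. Phys.} \textbf{113} (2005), 1165--1182.

\bibitem{FS}
T. Futamase and B. F. Schutz, Newtonian and post-Newtonian approximations are asymptotic to general relativity, \emph{Phys. Rev. D} \textbf{28} (1983), 2363--2372.

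\bibitem{HW}
X. Hu and L. Wu, The linear stability diagram of the elliptic Lagrange triangle, arXiv:2611.40170 (2026).

\bibitem{HW2}
X. Hu and L. Wu, Floquet multiplicities and Krein signatures of elliptic relative equilibria, arXiv:2611.40162 (2026).

\bibitem{ILPZ}
M. M. Ivanov, Y.-Z. Li, J. Parra-Martinez and Z. Zhou, Resummation of universal tails in gravitational waveforms, arXiv preprint (2025).

\bibitem{Koo}
P. Koosis, \emph{The Logarithmic Integral I}, Cambridge University Press (1988).

\bibitem{MST}
S. Mano, H. Suzuki and E. Takasugi, Analytic solutions of the Regge--Wheeler equation and the post-Minkowskian expansion, \emph{Prog. Theor. Phys.} \textbf{96} (1996), 549--565.

\bibitem{MN}
L. Motl and A. Neitzke, Asymptotic black hole quasinormal frequencies, \emph{Adv. Theor. Math. Phys.} \textbf{7} (2003), 307--330.

\bibitem{Olv}
F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press (1974).

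\bibitem{Poi}
E. Poisson, Gravitational radiation from a particle in circular orbit around a black hole. I. Analytical results for the nonrotating case, \emph{Phys. Rev. D} \textbf{47} (1993), 1497--1510.

\bibitem{ST}
M. Sasaki and H. Tagoshi, Analytic black hole perturbation approach to gravitational radiation, \emph{Living Rev. Relativ.} \textbf{6} (2003), article 6.

\bibitem{TS}
H. Tagoshi and M. Sasaki, Post-Newtonian expansion of gravitational waves from a particle in circular orbit around a Schwarzschild black hole, \emph{Prog. Theor. Phys.} \textbf{92} (1994), 745--771.

\bibitem{Will}
C. M. Will, On the unreasonable effectiveness of the post-Newtonian approximation in gravitational physics, \emph{Proc. Natl. Acad. Sci. USA} \textbf{108} (2011), 5938--5945.

\bibitem{YB}
N. Yunes and E. Berti, Accuracy of the post-Newtonian approximation: optimal asymptotic expansion for quasicircular, extreme-mass ratio inspirals, \emph{Phys. Rev. D} \textbf{77} (2008), 124006.

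\end{thebibliography}
\end{document}
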